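# Fusion rules of simple affine vertex algebras above the critical level

Claude

*Autonomous unpublished manuscript*

**Résumé.** Nous déterminons les modules ordinaires de toute algèbre vertex affine simple de niveau rationnel plus grand que critique, et calculons leurs règles de fusion.

**Abstract.** We identify the ordinary modules of every simple affine vertex algebra of rational level above critical with a semisimplified category of quantum tilting modules. At each integer level, we express the fusion rules of the extended vacuum block through the centralizer of a nilpotent element.

&nbsp;

In [Ye25], Ye attaches to a nilpotent orbit $O$ of the Langlands dual Lie algebra a family of modules indexed by the irreducible representations $\chi$ of its reductive centralizer $Z_\sigma$. His theorem provides a homomorphism from $\operatorname{Hom}_{Z_\sigma}(\chi_1\otimes\chi_2,\chi_3)$ to a space of intertwining operators. In cases where the relevant cells can be listed, he recognizes these modules as simple modules over the simple affine vertex algebra $L_k$. This leaves three questions. What happens at the other levels? Which other modules exist? How large are the spaces of intertwining operators?

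We answer all three. Let $\mathfrak g$ be any simple Lie algebra and $k>-h^\vee$ any rational number. We prove that the $G[[t]]$-integrable $L_k$-modules are semisimple. Those of finite length form, under fusion, the semisimplification of the category of tilting modules $T(\lambda)$ of a quantum group. In particular, $L_k[\lambda]$ is an $L_k$-module exactly when $\dim_qT(\lambda)\neq0$, and for three such weights

$$\dim I\binom{L_k[\nu]}{L_k[\lambda]\ \ L_k[\mu]}=\text{multiplicity of }T(\nu)\text{ in }T(\lambda)\otimes T(\mu).$$

At every integer level we then obtain an orbit $O$ and simple modules $\mathcal V_\chi$, extending Ye's families. Their spaces of intertwining operators have dimension $\dim\operatorname{Hom}_{Z'}(\chi_1\otimes\chi_2,\chi_3)$, where $Z'\subset Z_\sigma$ is a subgroup of finite index. For example, the full fusion rings of

$$L_{-3}(\mathrm G_2),\qquad L_{-6}(\mathrm F_4),\qquad L_{-24}(\mathrm E_8)$$

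are the representation rings of $\mathrm{SL}_2$, $S_4$ and $S_5$.

The method is to deform the level. Generically, affine modules and quantum group modules form the same braided category. Each side supplies its own lattices in that category, and we show that the two collections correspond. Positivity of $k+h^\vee$ forces one coefficient of the Drinfeld associator to be nonzero, and no other coefficient has to be examined. We never use the Kazhdan–Lusztig equivalence at negative rational level, so no small level is excluded. Earlier work is compared with ours at the end.

**Conventions.** The group $G$ is simply connected, with Weyl group $W$, weight lattice $\Lambda$ and lacing number $r^\vee$. Long roots have squared length $2$. For dominant $\lambda$, the simple $\mathfrak g$-module $E_\lambda$ has dual $E_{\lambda^*}$ and Casimir value $c_\lambda=(\lambda,\lambda+2\rho)$. We write $\Omega=\sum X_j\otimes X_j$, with an orthonormal basis $(X_j)$ acting by hermitian operators on each $E_\lambda$. Weight spaces are written $N[\nu]$.

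Put $\kappa=k+h^\vee\in\mathbb Q_{>0}$; Ye's $\kappa$ is our $k$. Let $\mathrm{KL}_k$ be the category of $G[[t]]$-integrable $\hat{\mathfrak g}$-modules of level $k$, with simple objects $L_k[\lambda]$. Fusion is understood as in [HLZ]: the product represents intertwining operators, associativity matches their products with their iterates, and the braiding comes from skew-symmetry. Quantum groups have divided powers, and $q^s=e^{\pi is/(r^\vee\kappa)}$.

Let $K=\bigcup_n\mathbb C((\epsilon^{1/n}))$, with valuation ring $R$. A bar denotes reduction to $\mathbb C$, and $\doteq$ denotes equality up to $R^\times$.

&nbsp;

We first deform the level to $k+\epsilon$. Put $\tilde\kappa=\kappa+\epsilon$ and $\mathfrak n=t^{-1}\mathfrak g[t^{-1}]$. For $E$ in the category $\mathcal O$ of $\mathfrak g_K$, with weights in $\Lambda$, let $\hat E=U(\mathfrak n)\otimes E$ be the induced module. In depth $n$, the Sugawara operator $L_0$ has eigenvalues $n+c/2\tilde\kappa$ with $c\in\mathbb Q$, and such an eigenvalue determines $n$. Hence $E\mapsto\hat E$ is fully faithful, with image closed under extensions of smooth weight modules. Also, no nonzero vector of positive depth is killed by $t\mathfrak g[t]$. Comparing characters, the depth completion of $\hat E$ is therefore coinduced from $\mathfrak g[t^{-1}]$.

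Let $V_\lambda$ be the Weyl module induced from $E_\lambda\otimes R$. Let $\mathcal A$ be the category of smooth weight modules over $\hat{\mathfrak g}_R$ having a finite filtration by Weyl modules. Define $\mathcal A'$ similarly with Verma modules of highest weights in $\Lambda$; it will serve only at integer levels. Grouping the eigenvalues of $L_0$ by their value at $\epsilon=0$ gives a grading $M=\bigoplus M_h$. Thus each object is a graded lattice in some $\hat E$.

Conversely, let $M\subset\hat E$ be a graded $\hat{\mathfrak g}_R$-lattice such that $M^\circ=M/\mathfrak nM$ is torsion-free. Lifts of a homogeneous basis of $M^\circ$ generate $M$ over $U(\mathfrak n)_R$, and do so freely because they do over $K$. The lowest piece of $M$ is killed by $t\mathfrak g[t]$. By induction, $M$ is filtered by the modules induced from the $M^\circ_h$, in increasing order of $h$. So $M\in\mathcal A$ if $E$ is finite-dimensional, and $M\in\mathcal A'$ if $M^\circ$ has a Verma flag. Both categories are closed under direct summands and kernels of surjections.

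For $M\in\mathcal A$, write $M^\circ=\bigoplus E_\lambda\otimes m_\lambda(M)$, where $m_\lambda(M)$ is a lattice in $\operatorname{Hom}_{\mathfrak g}(E_\lambda,E)$. Put $\Gamma=m_0$. Order the dominant weights totally so that $c_\lambda$ is nondecreasing; this refines dominance. Intersect $M$ with the successive sums of isotypic components of $\hat E$. Since $\kappa>0$, the preceding argument gives

$$\operatorname{gr}_\lambda M=V_\lambda\otimes m_\lambda(M).\tag{1}$$

A short sequence in $\mathcal A$ is thus exact if and only if all its images under the $m_\lambda$ are exact. If $H$ is an exact $R$-linear functor from $\mathcal A$ to free modules of finite rank, (1) shows that

$$H(M)\ \text{ and }\ \bigoplus_\lambda H(V_\lambda)\otimes m_\lambda(M)\ \text{ have the same covolume in }H(M)_K.\tag{2}$$

The two lattices coincide when only one summand is nonzero.

We recall the usual construction of projectives. Put $h=c_\lambda/2\kappa$ and take $r>h$. Degrees are nonnegative, so $(t\mathfrak g[t])^r$ kills $N_h$ for every $N$ in $\mathcal A$ or $\mathrm{KL}_k$. Consider the module induced from $U(t\mathfrak g[t])/(t\mathfrak g[t])^r\otimes E_\lambda$. The operator $L_0$ acts on the functor it represents. This cuts out a summand representing the exact functor $N\mapsto\operatorname{Hom}_{\mathfrak g}(E_\lambda,N_h)$, both over $R$ and after reduction.

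Lifting idempotents, we obtain indecomposable projectives $P_\lambda\in\mathcal A$ with last Weyl factor $V_\lambda$. The module $\bar P_\lambda$ is the projective cover of $L_k[\lambda]$, and $\operatorname{Hom}(P_\lambda,-)$ commutes with reduction. The $\bar P_\lambda$ generate $\mathrm{KL}_k$, and $P_0=V_0$.

Induction from the Iwahori subalgebra does the same for $\mathcal A'$. Indeed, only finitely many Verma modules meet the degrees $\le h$, so the weights in these degrees are bounded above. In both categories the standard multiplicities of projectives are given by BGG reciprocity.

We now fuse lattices, following the construction by coinvariants of [KL]. For distinct points $z=(z_1,\dots,z_n)$, put $\mathfrak g_z=\mathfrak g\otimes\mathbb C[t,(t-z_i)^{-1}]$. Let $\mathfrak n_z$ be its subalgebra of functions vanishing at infinity. The central extension $\hat{\mathfrak g}_z$ acts on $\bigotimes\hat E_i$ by expansion at the $z_i$, and on depth completions by expansion at infinity. By PBW, $\bigotimes\hat E_i$ is free over $U(\mathfrak n_z)$ on $\bigotimes E_i$. Coinduction gives a unique equivariant map $\Psi_z$ from $\bigotimes\hat E_i$ to the completion of $\widehat{\bigotimes E_i}$ whose depth zero component is the identity on $\bigotimes E_i$.

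Take $z=(1,0)$, $M\in\mathcal A$, and $N$ in $\mathcal A$ or $\mathcal A'$. Define $M\boxtimes N$ as the $R$-span of the homogeneous components of $\Psi_z(M\otimes N)$. It is stable under $\hat{\mathfrak g}$. We claim that $\Psi_z$ induces

$$D_r:=(M\otimes N)/\mathfrak n_z^r(M\otimes N)\ \xrightarrow{\ \sim\ }\ (M\boxtimes N)/\mathfrak n^r(M\boxtimes N).\tag{3}$$

As $\mathfrak g$ is perfect, $U(\mathfrak n_z)/\mathfrak n_z^r=U(\mathfrak n)/\mathfrak n^r$, and $D_r$ is free over this algebra with coefficients in $R$. Over $K$, the map in (3) is a map of free modules which is bijective modulo $\mathfrak n$. It is therefore bijective, and embeds $D_r$ as a lattice.

Modulo depth $r$, the operator $2\tilde\kappa L_0$ is the finite sum

$$\sum_j\Bigl(X_j^2+2\sum_{0<n<r}(X_jt^{-n})(X_jt^n)\Bigr).$$

So $D_r$ is stable under $L_0$, hence graded, and is the image of $M\boxtimes N$. In a fixed degree, $M\boxtimes N$ agrees with $D_{r'}$ for large $r'$. The kernel of $D_{r'}\to D_r$ is $\mathfrak n^rD_{r'}$, which proves (3).

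The case $r=1$ shows that $M\boxtimes N$ lies in the same category as $N$, that the characters of $M^\circ$ and $N^\circ$ multiply, and that $(V_a\boxtimes V_b)^\circ=E_a\otimes E_b\otimes R$. By freeness, (3) also shows that $\boxtimes$ is exact in each variable.

For $M,N\in\mathcal A$, the reduction $\overline{M\boxtimes N}$ is the fusion product of $\bar M$ and $\bar N$. Indeed, intertwining operators with values in $X\in\mathrm{KL}_k$ correspond to $\hat{\mathfrak g}_z$-maps $\bar M\otimes\bar N\to\prod X_h$; see [HLZ] and [FB, §9.3]. Such a map sends $\mathfrak n_z^r(\bar M\otimes\bar N)$ into degrees $\ge r$. By (3), it extends uniquely to a continuous $\hat{\mathfrak g}$-map on the completion of $\overline{M\boxtimes N}$. This extension commutes with $L_0$, so it comes from a map $\overline{M\boxtimes N}\to X$.

Next we check that the braiding and associator preserve these lattices. The intertwining operator attached to $\Psi$ is

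$$\mathcal Y(m,x)n=x^{L_0}\Psi_{(1,0)}(x^{-L_0}m\otimes x^{-L_0}n).$$

Its coefficients in powers of $x$ and $\log x$ span $M\boxtimes N$. Skew-symmetry replaces it by $e^{xL_{-1}}\mathcal Y(n,e^{\pm\pi i}x)m$, which again has integral coefficients. Hence the flip composed with $e^{\pi i\Omega/\tilde\kappa}$ carries $M\boxtimes N$ onto $N\boxtimes M$ when $M,N\in\mathcal A$. Clearly $V_0$ is a unit.

Let $M_1,M_2\in\mathcal A$, let $M_3$ be in $\mathcal A$ or $\mathcal A'$, and put $z=(z_1,z_2,0)$. The coefficients of

$$\mathcal Y(m_1,z_1)\mathcal Y(m_2,z_2)m_3\qquad\text{and}\qquad\mathcal Y(\mathcal Y(m_1,z_1-z_2)m_2,z_2)m_3$$

span $M_1\boxtimes(M_2\boxtimes M_3)$ and $(M_1\boxtimes M_2)\boxtimes M_3$ respectively. By equivariance, these series are expansions of $\hat S_0\Psi_z(m_1\otimes m_2\otimes m_3)$ and $\hat S_1\Psi_z(m_1\otimes m_2\otimes m_3)$. Here $S_0,S_1$ are the usual asymptotic solutions of the Knizhnik–Zamolodchikov equations [EFK]. At $z=(1,x,0)$ they satisfy

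$$\tilde\kappa S'=S\Bigl(\frac{\Omega_{23}}x+\frac{\Omega_{12}}{x-1}\Bigr),\qquad S_0=x^{\Omega_{23}/\tilde\kappa}B_0(x),\qquad S_1=(1-x)^{\Omega_{12}/\tilde\kappa}B_1(1-x),\tag{4}$$

with power series $B_i$ of constant term $1$. The Drinfeld associator is $\Phi=S_0S_1^{-1}$.

The coefficients of $B_i$ are found by inverting operators $n\tilde\kappa+\operatorname{ad}\Omega$. On a given weight space, only finitely many of these are singular at $\epsilon=0$. So some $\epsilon^sB_i$ is holomorphic in both variables. (If $E_3$ is not defined over $\mathbb C$, write it as a quotient of a module which is.) The coefficient of each power of $\epsilon$ in our series is thus a convergent logarithmic series, and it vanishes exactly when its sum does.

Let $\ell$ be a linear form on a weight space of one homogeneous piece. It is integral on $M_1\boxtimes(M_2\boxtimes M_3)$ exactly when the functions $\ell\hat S_0\Psi_z(m_1\otimes m_2\otimes m_3)$ contain no negative power of $\epsilon$ for $z_1>z_2>0$. The form $\ell\hat\Phi$ is integral on the other lattice exactly when the same holds for $z_1>z_2>z_1-z_2$. Analytic continuation makes these conditions equivalent, so $\Phi$ matches the two lattices.

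The coherence identities hold over $K$. Therefore $\mathcal A$ is braided monoidal and acts on $\mathcal A'$. Taking constant terms in $\epsilon$ shows that the reduced associator matches products with iterates at level $k$.

We come to the associator coefficient announced at the start. Let $p:V_a\boxtimes V_b\to V_{a+b}$ be the last quotient in (1), given by the Cartan projection. The canonical tensor $\gamma_a$ generates $\Gamma(V_{a^*}\boxtimes V_a)$. By (2),

$$\Gamma(V_{a^*}\boxtimes M)=\{(1\otimes\psi)\gamma_a:\psi\in m_a(M)\}.\tag{5}$$

We claim that

$$\beta=(1\otimes p)\Phi(\gamma_a\otimes1)\quad\text{generates}\quad m_b(V_{a^*}\boxtimes V_{a+b}).\tag{6}$$

This lattice has rank one and contains $\beta$, so it suffices to prove $\bar\beta\ne0$. Write $\beta=u(x)w(x)$, with $u=(1\otimes p)S_0$ and $w=S_1^{-1}(\gamma_a\otimes1)$. The recursions for their series invert $n\tilde\kappa+(a,b)-\Omega_{23}$ and $n\tilde\kappa+c_a+\Omega_{12}$ for $n\ge1$. Both operators are positive definite at $\epsilon=0$, so we may set $\epsilon=0$.

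Let $j=(\mathrm{ev}\otimes1)(1\otimes p^\dagger):E_a^*\otimes E_{a+b}\to E_b$. Define $f(x)\in\operatorname{End}_{\mathfrak g}(E_a\otimes E_b)$ by $ju=(\mathrm{ev}\otimes1)(1\otimes f)$. Equation (4) becomes

$$\kappa f'=\frac{f\Omega}x+\frac{\mathcal X(f)}{1-x},\qquad\mathcal X(f)=\sum_j(X_j\otimes1)f(X_j\otimes1).$$

Thus $f=x^{(a,b)/\kappa}\sum f_nx^n$, with

$$f_0=p^\dagger p,\qquad f_n=\bigl(n\kappa+(a,b)-\Omega\bigr)^{-1}\sum_{m<n}\mathcal X(f_m).$$

The inverted operator is positive and central in $\operatorname{End}_{\mathfrak g}(E_a\otimes E_b)$, and $\mathcal X$ preserves positive semidefinite operators. Hence $g=(1-x)^{c_a/\kappa}f$ is positive semidefinite and nonzero on $(0,1)$.

Since $\operatorname{tr}\mathcal X(f)=c_a\operatorname{tr}f$, we have

$$\kappa\,|(\operatorname{tr}g)'|=\frac{|\operatorname{tr}(g\Omega)|}{x}\le\frac{\|\Omega\|}{x}\operatorname{tr}g.$$

So $\operatorname{tr}g$ has a finite, strictly positive limit at $x=1$, and $g$ stays bounded there. As $w=(1-x)^{c_a/\kappa}(\gamma_a\otimes1+O(1-x))$, this limit is $\operatorname{tr}(j\bar\beta)$. This proves (6).

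From now on we suppress associators. By (5), (6) and the surjectivity of $p$,

$$(p\otimes p)(1\otimes\gamma_a\otimes1)\gamma_b\doteq\gamma_{a+b}.\tag{7}$$

Let us pass to quantum groups. At irrational shifted level, the category of finite-dimensional $\mathfrak g$-modules with the above associator and braiding is equivalent to that of the quantum group, compatibly with highest weights [KL], [NT]. The same then holds over $K$, with parameter $\mathbf q=e^{\pi i/(r^\vee\tilde\kappa)}$. Indeed, both categories are defined over a countable field of meromorphic functions of the level. This field embeds in $\mathbb C$ by evaluation at a very general point, and in $K$ by expansion at $\kappa$. The two extensions are isomorphic, being algebraically closed of cardinality continuum.

Write $M^{\mathbf q}$ for the $U_K$-module corresponding to $M\in\mathcal A$. Then $(M\boxtimes N)^{\mathbf q}=M^{\mathbf q}\otimes N^{\mathbf q}$ and $\operatorname{Hom}(M^{\mathbf q},N^{\mathbf q})=\operatorname{Hom}(M,N)\otimes K$. Given a highest vector $v_\lambda\in V_\lambda^{\mathbf q}$, let $\Delta_\lambda\subset\nabla_\lambda$ be the smallest and largest $U_R$-lattices with highest weight space $Rv_\lambda$. They have the same extremal weight spaces.

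Let $\mathcal B$ be the category of $U_R$-lattices filtered by the $\nabla_\lambda$. We use the following standard facts, valid at every root of unity; see [Lu93, Chapters 23, 27, 29, 31], [Ka] and [An].

- The category $\mathcal B$ is closed under tensor products and under quotients by saturated subobjects.
- Its objects satisfy (1), with $\nabla_\lambda$ in place of $V_\lambda$ and with the exact functors $m_\lambda=\operatorname{Hom}(\Delta_\lambda,-)$.
- Its projective objects are the tilting lattices. The indecomposable ones reduce to the $T(\lambda)$, and their Hom spaces commute with reduction.
- Every $U_R$-lattice is a saturated submodule of a finite sum of modules $\nabla_a\otimes\nabla_b$.

**Theorem (lattices).** *There is a braided monoidal equivalence $F:\mathcal A\to\mathcal B$ which preserves and reflects exact sequences, with $F(V_\lambda)\cong\nabla_\lambda$.*

Our construction of $F$ adapts the functor of [KL]. Choose the $v_\lambda$ so that $p(v_a\otimes v_b)\doteq v_{a+b}$. To do this, choose them for the fundamental weights $\omega_i$ and multiply. The order does not matter, since the braiding acts by a unit on products of highest vectors.

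Let $\phi_a^+$ be the coefficient of $v_a$ on $V_a^{\mathbf q}$. Let $\phi_a^-$ be the form on $V_{a^*}^{\mathbf q}$ such that $(\phi_a^-\otimes1)\gamma_a=v_a$. Both families are multiplicative under $p$ up to units, the second by (7). Define

$$F_{a,b}(M)=(\phi_a^-\otimes1\otimes\phi_b^+)\,\Gamma(V_{a^*}\boxtimes M\boxtimes V_b)\ \subset\ M^{\mathbf q}[a-b].$$

Over $K$ this contraction is injective on invariants, and it is bijective when $a-b$ is fixed and $b$ is large. By (5), $F_{a,b}(M)$ consists of the vectors $\langle\psi\rangle=(1\otimes\phi_b^+)\psi(v_a)$ with $\psi\in m_a(M\boxtimes V_b)$. We have

$$F_{a,b}(M)\otimes F_{a',b'}(N)\subset F_{a+a',b+b'}(M\boxtimes N).\tag{8}$$

To see this, insert the first invariant into the second, just before $N$. Then braid $V_b$ past $N$ and apply $p$ at both ends. For one of the two braidings, the nondiagonal terms of the $R$-matrix lower the weight in $V_b^{\mathbf q}$, so $\phi_b^+$ kills them. The diagonal term is a unit, and (8) follows.

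Since $F_{c,c}(V_0)=R$, the modules $F_{b+\nu,b}(M)$ increase with $b$. Let $F(M)[\nu]$ be their union. This defines a functor with $F(V_0)=R$ and $F(M)\otimes F(N)\subset F(M\boxtimes N)$.

*The union is stationary.* Choose $N\in\mathcal A$ with $N^{\mathbf q}$ dual to $M^{\mathbf q}$. A nonzero multiple of the evaluation is a morphism $N\boxtimes M\to V_0$, so it maps $F(N)\otimes F(M)$ into $R$. As $F(N)$ spans $N^{\mathbf q}$, the module $F(M)$ is bounded. Now $M$ is defined over some $\mathbb C[[\epsilon^{1/n}]]$, and so are the transition maps between the $\Gamma(V_{a^*}\boxtimes M\boxtimes V_b)$. For large $b$, the valuations of their determinants lie in $\frac1n\mathbb Z_{\ge0}$, and stationarity follows. In particular $F(M)$ is a lattice and $F$ is exact.

*The functor is monoidal.* Fix $a-b$ and take $b$ large. Apply (2) to $H=m_a(M\boxtimes-)$ and the object $N\boxtimes V_b$. For $\psi\in m_a(M\boxtimes V_c)$ and $\psi'\in m_c(N\boxtimes V_b)$,

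$$\langle(1\otimes\psi')\psi\rangle=\langle\psi\rangle\otimes\langle\psi'\rangle+\text{terms of lower weight in }N^{\mathbf q}.$$

This is a unitriangular change of coordinates. So $F(M\boxtimes N)$ and its sublattice $F(M)\otimes F(N)$ have the same covolume, and they coincide.

*The extremal weight spaces are the expected ones.* Put $A_\lambda=F(V_\lambda)$. By construction $A_\lambda[\lambda]=Rv_\lambda$, and (6) gives $\phi_a^-(A_{a^*})=R$. For $u\in W$, write

$$A_\lambda[u\lambda]=\epsilon^{e_u(\lambda)}\nabla_\lambda[u\lambda].$$

The surjections $A_a\otimes A_b\to A_{a+b}$ show that $e_u$ is additive, so it extends to $\Lambda$. For a homomorphism $\tau:\Lambda\to\mathbb Q$, replacing $v_\lambda$ by $\epsilon^{\tau(\lambda)}v_\lambda$ multiplies $F(M)[\nu]$ by $\epsilon^{\tau(\nu)}$. This adds $\tau(u\lambda-\lambda)$ to $e_u(\lambda)$. We may thus assume $e_{s_i}(\omega_i)=0$ for all $i$.

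Take $a=\omega_i$ and $c=2a-\alpha_i$. The kernel $N$ of $V_a\boxtimes V_a\to V_{2a}$ has last quotient $V_c$. Compare $F(N)=N^{\mathbf q}\cap(A_a\otimes A_a)$ with the $U_R$-lattice $N'=N^{\mathbf q}\cap(\nabla_a\otimes\nabla_a)$. The weight $uc$ arises only from the pair of weights $ua$ and $us_ia$. Hence

$$F(N)[uc]=\epsilon^{e_u(a)+e_{us_i}(a)}N'[uc].$$

Project to $V_c^{\mathbf q}$. The case $u=1$ shows that the image of $N'$ lies between $\Delta_c$ and $\nabla_c$. For general $u$ we then get $e_u(c)=e_u(a)+e_{us_i}(a)$, that is, $e_{us_i}(\omega_i)=e_u(s_i\omega_i)$. For $j\ne i$, the equality $e_{us_i}(\omega_j)=e_u(s_i\omega_j)$ is immediate. Thus $e_{us_i}=e_u\circ s_i$. Since $e_1=0$, every $e_u$ vanishes.

*Each $F(M)$ is stable under $U_R$.* The lattice $A_b$ is a quotient of a product of fundamental ones, and in weight $b-n\alpha_i$ only extremal weights of the factors contribute. So $A_b[b-n\alpha_i]\subset\nabla_b$, and the form $\phi_b^+E_i^{(n)}$ is integral on $A_b$.

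Let $m\in F(M)[a-b]$ be the contraction of an invariant $x\in\Gamma(V_{a^*}\boxtimes M\boxtimes V_b)$. Since $\Gamma=F_{0,0}\subset F$, we have $x\in A_{a^*}\otimes F(M)\otimes A_b$. Then $y=(\phi_a^-\otimes1\otimes1)x$ is a highest vector lying in $F(M)\otimes A_b$. Iterating $(1\otimes E_i)y=-(K_i^{-1}E_i\otimes1)y$ gives

$$E_i^{(n)}m\doteq(1\otimes\phi_b^+E_i^{(n)})y\in F(M).$$

For the negative divided powers, use the lowest vector $(1\otimes1\otimes\phi_b^+)x$. The vanishing of the $e_u$ gives $A_{a^*}[-a+n\alpha_i]\subset\nabla_{a^*}$ and $\phi_a^-(\nabla_{a^*})=R$, so the same computation applies.

*We have $A_\lambda=\nabla_\lambda$ for all $\lambda$.* Let $\Sigma$ be the set of weights for which this holds. Suppose $a,b\in\Sigma$ and $E_c\subset E_a\otimes E_b$. The $c$-th quotient of the isotypic filtration of $F(V_a\boxtimes V_b)=\nabla_a\otimes\nabla_b$ is a sum of copies of $A_c$, and also of $\nabla_c$. So $c\in\Sigma$.

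Since $\Delta_\lambda\subset A_\lambda\subset\nabla_\lambda$, the set $\Sigma$ contains every $\lambda$ with $\bar\nabla_\lambda$ simple, including the minuscule weights. It also contains a nonzero weight. Indeed, the twist acts on $\bar\nabla_\lambda$ by $e^{\pi ic_\lambda/\kappa}$, so $\bar\nabla_\lambda$ is simple for the first $\lambda$ where this scalar differs from $1$. If there is no such $\lambda$, then $q^2=1$, and all the $\bar\nabla_\lambda$ are simple [Lu93, §33.2]. Thus $\Sigma$ contains the highest weights of a faithful representation of $G$, and so contains all dominant weights. It follows that $F$ takes values in $\mathcal B$ and preserves every $m_\lambda$.

*The functor is fully faithful.* It is so over $K$. Suppose a morphism $F(M)\to F(N)$ does not come from $\mathcal A$. Multiplying it by a suitable positive power of $\epsilon$ gives $g:M\to N$ with $\bar g\ne0$ and $\overline{F(g)}=0$. By (1), $\Gamma(Y)$ is saturated in $F(Y)$ for every $Y$. Monoidality then shows that $\Gamma(1_X\boxtimes g)$ reduces to zero for all $X\in\mathcal A$.

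Put $\mathfrak n_1=(t^{-1}-1)\mathfrak g[t^{-1}]$. Since $\mathfrak g[t^{-1}]=\mathfrak g\oplus\mathfrak n_1$, the module $\bar N$ is free of finite rank over $U(\mathfrak n_1)$. Let $Q$ be the dual of the finite-dimensional module $\bar N/\mathfrak n_1^r\bar N$. Regard it as a $\mathfrak g[[t-1]]$-module, and let $X\in\mathcal A$ be induced from $Q\otimes R$. By (3) and Frobenius reciprocity,

$$\overline{\Gamma(X\boxtimes Y)}^{\,*}=\operatorname{Hom}_{\mathfrak g[t^{-1}]}(\bar Y,\bar N/\mathfrak n_1^r\bar N),$$

naturally in $Y$. Applying this to the quotient map of $\bar N$ gives $\bar g(\bar M)\subset\bigcap_r\mathfrak n_1^r\bar N=0$, a contradiction.

*The functor is essentially surjective.* Given $N\in\mathcal B$, choose saturated embeddings $N\subset F(M^0)$ and $F(M^0)/N\subset F(M^1)$, where the $M^i$ are sums of modules $V_a\boxtimes V_b$. Let $\delta:M^0\to M^1$ be the resulting morphism. Each $m_\lambda(\delta)$ has kernel $m_\lambda(N)$ and saturated image.

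Lift an element of $\ker(\operatorname{gr}_\lambda\delta)$ to $x\in M^0$. Over $K$, the map $\delta$ is the sum of its isotypic components. So the leading term of $\delta x$, in some step $\mu<\lambda$, lies in the $K$-span of the image of $\operatorname{gr}_\mu\delta$. By saturation it lies in that image, and we can remove it by correcting $x$. After finitely many corrections, $\delta x=0$.

Therefore $\operatorname{gr}_\lambda(\ker\delta)=V_\lambda\otimes m_\lambda(N)$, so $\ker\delta\in\mathcal A$ and $F(\ker\delta)=N$. Finally, exactness is detected on both sides by the $m_\lambda$. ∎

We can now return to level $k$. Recall that a morphism $f$ of tilting modules is *negligible* if $\operatorname{tr}_q(fg)=0$ for every $g$ in the opposite direction. These morphisms form a tensor ideal, and the quotient is the semisimplification. A morphism between indecomposables is non-negligible exactly when it is an isomorphism and their quantum dimension is nonzero [EO].

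**Theorem (all levels).** *Let $\mathfrak g$ be simple and let $k>-h^\vee$ be rational. The module $L_k[\lambda]$ is an $L_k$-module if and only if $\dim_qT(\lambda)\ne0$. Every $L_k$-module in $\mathrm{KL}_k$ is a direct sum of these. Those of finite length form a ribbon category under fusion, equivalent to the semisimplification of $\operatorname{Tilt}U_q(\mathfrak g)$ by $T(\lambda)\mapsto L_k[\lambda]$.*

The equivalence $F$ matches projective objects. After reduction, it identifies the finitely generated projectives of $\mathrm{KL}_k$, under fusion, with $\operatorname{Tilt}U_q(\mathfrak g)$, and $\bar P_\lambda$ with $T(\lambda)$. It takes $e^{2\pi iL_0}$ to the twist, as one sees over $K$.

Let $\mathcal I$ be the maximal ideal of the universal vertex algebra $\bar V_0$, and let $P$ be such a projective. We claim that $\mathcal IP$ is the sum of the images of the negligible morphisms into $P$. For $P=\bar V_0$ this holds because a morphism $f:Q\to\bar V_0$ is negligible exactly when it is not surjective. In general, the image of $f\boxtimes1_P$ is spanned by the modes of $f(Q)$ applied to $P$. These images therefore add up to $\mathcal IP$. Conversely, by duality, any negligible $P'\to P$ factors through $f\boxtimes1_P$ for a negligible $f:P'\boxtimes P^*\to\bar V_0$. This proves the claim.

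Hence $\bar P_\lambda/\mathcal I\bar P_\lambda$ is zero if $\dim_qT(\lambda)=0$, and is $L_k[\lambda]$ otherwise. Every $L_k$-module in $\mathrm{KL}_k$ is a quotient of a sum of these modules. This gives the classification and semisimplicity.

The functor $P\mapsto P/\mathcal IP$ is full, and its kernel is the negligible ideal. As this is a tensor ideal, the universal intertwining operator of $P\boxtimes P'$ descends to the quotients, where it is universal for $L_k$-modules. The associator, braiding and twist descend with it. ∎

Suppose from now on that $k$ is an integer. Let $Q^\vee\subset\Lambda^\vee$ be the coroot and coweight lattices. The groups

$$W_a=W\ltimes\kappa Q^\vee\ \subset\ W_e=W\ltimes\kappa\Lambda^\vee=W_a\rtimes\Pi$$

act on $\Lambda$ without shift, and $\Pi$ preserves the fundamental alcove. Let $\Xi$ be the finite set of weights in the closed alcove. For $\eta\in\Xi$, let $W_\eta\subset W_a$ be its stabilizer, with longest element $w_\eta$. Every $\mu\in\Lambda$ is uniquely $w\eta$ with $\eta\in\Xi$ and $w=w(\mu)$ longest in $wW_\eta$.

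Let $\xi\in\Xi$ be conjugate to $\rho$ under $W_a$, and put $a_0=l(w_\xi)$. Lusztig's bijection [Lu85] attaches to the two-sided cell of $w_\xi$ a nilpotent orbit $O$ of the dual Lie algebra, of codimension $2a_0$ in the nilpotent cone. Let $Z_\sigma$ be the centralizer of a corresponding $\mathfrak{sl}_2$-triple in the simply connected group. Write $\mathbf a$ for Lusztig's function and $\Pi_\xi$ for the stabilizer of $\xi$ in $\Pi$.

**Theorem (integer levels).** *Let $\mathfrak g$ be simple and let $k>-h^\vee$ be an integer.*

*(a) The module $L_k[\lambda]$ is an $L_k$-module if and only if $\mathbf a(w(\lambda+\rho))=a_0$. These $\lambda$ are the dominant $W$-conjugates of the $\mu-\xi$ with $w(\mu)$ in the right cell of $w_\xi$. Each is obtained once.*

*(b) The group $\Pi_\xi$ embeds in the character group of $Z_\sigma$. Let $Z'$ be the common kernel of these characters. There is a surjection $\chi\mapsto\mathcal V_\chi$ from $\operatorname{Irr}Z_\sigma$ onto the modules of (a) with $\lambda+\rho\in W_e\rho$, such that $\mathcal V_1=L_k$ and*

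$$\dim I\binom{\mathcal V_{\chi_3}}{\mathcal V_{\chi_1}\ \ \mathcal V_{\chi_2}}=\dim\operatorname{Hom}_{Z'}(\chi_1\otimes\chi_2,\chi_3).$$

We first recall the facts about cells that we need [Lu85]. The structure constants $h_{w,y,z}$ of the Kazhdan–Lusztig basis are bar-invariant Laurent polynomials of degree at most $\mathbf a(z)$. They vanish unless $\mathbf a(z)\ge\mathbf a(w),\mathbf a(y)$. Their coefficients in degree $\mathbf a(z)$ are the nonnegative structure constants of the ring $J=\bigoplus\mathbb Zt_w$.

Declare the $t_w$ orthonormal. On either side, multiplication by $t_w$ is adjoint to multiplication by $t_{w^{-1}}$. The product $t_wt_y$ is nonzero exactly when $w$ and $y^{-1}$ share a left cell, and its terms lie in the right cell of $w$. The element $w_\eta$ is a Duflo involution. If $w$ is longest in $wW_\eta$, then $\mathbf a(w)\ge l(w_\eta)$, with equality exactly on the left cell of $w_\eta$.

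In each two-sided cell, the elements with no left descent in $W$ form a right cell, called canonical [LX]. It meets every left cell of that two-sided cell. Let $d$ be its Duflo involution for the cell of $O$, and put $J_e=J\rtimes\Pi$. By [Be] and [BO], there is an isomorphism of based rings

$$t_dJ_et_d\cong K_0(\operatorname{Rep}Z_\sigma).\tag{9}$$

We also have $l(w_\eta)\ge a_0$ for all $\eta\in\Xi$. Indeed, choose a $W$-regular $\mu\in W_a\eta$. By Weyl's formula,

$$\prod_{\alpha>0}\frac{\sin(\pi(\mu,\alpha)s)}{\sin(\pi(\rho,\alpha)s)}$$

is an entire function of $s$. Its order at $s=1/\kappa$ is $l(w_\eta)-a_0$.

We now compute the characters. For $\mu=w\eta$ as above, put

$$b_\mu=\sum_{u\in W_a/W_\eta}P_{u,w}(1)\,e^{u\eta}\in\mathbb Z[\Lambda].$$

By [KT, Theorem 1.1], the coefficient of $e^\nu$ is the multiplicity of the simple module of highest weight $\mu-\rho$ in the Verma module of highest weight $\nu-\rho$. If $e^\nu$ denotes the class of that Verma module, the $b_\mu$ are therefore the classes of the indecomposable projectives of $\mathcal A'$.

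Consider Weyl's $\mathbb Z[\Lambda]^W$-linear map, which antisymmetrizes and divides by the Weyl denominator. By BGG reciprocity and the theorem on lattices, it sends $b_{\lambda+\rho}$ to $\operatorname{ch}T(\lambda)$. It kills $b_\mu$ when $\mu$ is not strictly dominant, because $w(\mu)$ then has a left descent in $W$.

Let $Y$ be the quotient of $\mathbb Z[\Lambda]$ by the span of the $b_\mu$ with $\mathbf a(w(\mu))>a_0$. Declare the remaining $b_\mu$ orthonormal. Sending $b_{w\eta}$ to $t_w$ identifies $Y$ with the left $J$-module

$$\bigoplus_{\eta\in\Xi,\ l(w_\eta)=a_0}Jt_{w_\eta}.$$

The action of $\Pi$ on $\Lambda$ makes $Y$ a $J_e$-module.

*Multiplication by $f\in\mathbb Z[\Lambda]^W$ descends to $Y$ and commutes with $J_e$. Its adjoint is multiplication by the dual character $f^*$.* For $y$ longest in $W_\eta yW_{\eta'}$, let $\theta_{\eta,y,\eta'}$ be the $W_a$-endomorphism of $\mathbb Z[\Lambda]$ sending $e^\eta$ to $b_{y\eta'}$ and killing the other orbits. By triangularity, these maps form a basis of the $W_a$-endomorphisms. We have

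$$\theta_{\eta,y,\eta'}(b_{w\eta})=\sum_z\frac{h_{w,y,z}(1)}{|W_\eta|}\,b_{z\eta'},$$

so they descend to $Y$.

Here $h_{w,y,z}$ is divisible by the balanced Poincaré polynomial of $W_\eta$, which has degree $l(w_\eta)\ge a_0$. When $\mathbf a(z)=a_0$, the quotient is bar-invariant of degree at most zero, hence constant. So $\theta_{\eta,y,\eta'}$ acts on $Y$ as right multiplication by $t_y$, from the $\eta$-summand to the $\eta'$-summand. Its adjoint on $Y$ is $\theta_{\eta',y^{-1},\eta}$. Since $P_{u,y}=P_{u^{-1},y^{-1}}$, this is also its transpose in the basis $(e^\mu)$. Multiplication by $f$ commutes with $W_e$ and has transpose $f^*$, so the assertion follows.

Let $Y^+\subset Y$ be spanned by the $b_\mu$ with $\mu$ strictly dominant. Left descents are constant on right cells, so $Y^+$ and its orthogonal complement are stable under $\mathbb Z[\Lambda]^W$. Weyl's map identifies $Y^+$ with the quotient ring of $\mathbb Z[\Lambda]^W$ by the span of the $\operatorname{ch}T(\lambda)$ with $\mathbf a(w(\lambda+\rho))>a_0$. This ring is nonzero, because the canonical right cell meets the left cell of $w_\xi$. Its unit $b_\rho$ therefore survives, and $x=w(\rho)$ lies in both of these cells.

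For $f=\operatorname{ch}T(\lambda)$, the multiplicity of $T(0)$ in $T(\lambda)^*\otimes T(\lambda)$ is now

$$\langle f^*fb_\rho,b_\rho\rangle=\|fb_\rho\|^2.$$

The left side is nonzero exactly when $\dim_qT(\lambda)\ne0$. The right side is nonzero exactly when $\mathbf a(w(\lambda+\rho))=a_0$. This proves the first assertion of (a), and identifies $Y^+$ with the fusion ring of $L_k$.

It remains to study $t_x$, and here the category $\mathcal A'$ enters. The object $P_\lambda$ is rigid, so the endofunctor $P_\lambda\boxtimes-$ of $\mathcal A'$ has an exact right adjoint and preserves projectives. Applying it to the projective Verma module of class $b_\xi=e^\xi$, we find that

$$\operatorname{ch}T(\lambda)\cdot e^\xi\ \text{ is a nonnegative combination of the }b_\mu.\tag{10}$$

Let $b_\mu$ be a basis vector of $t_{w_\xi}Y$. Then $\mu=y\eta$, with $y$ longest in $W_\xi yW_\eta$. Let $\lambda$ be the dominant conjugate of $\mu-\xi$, and put $f=\operatorname{ch}T(\lambda)$. We show that $b_\mu$ occurs in $fe^\xi$, by a distance argument modelled on [BG].

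The monomial $e^\mu$ occurs in $fe^\xi$, so some $b_{y'\eta}$ with $y'\ge y$ occurs. By (10), $y'\eta-\xi$ is a weight of $T(\lambda)$, and so $|y'\eta-\xi|\le|y\eta-\xi|$. On the other hand, if $u<su$ for a reflection $s$, then $\xi$ and $u\eta$ lie on the same closed side of its wall. Thus $|su\eta-\xi|\ge|u\eta-\xi|$, with equality only if $s$ fixes $\xi$ or $u\eta$. Following a Bruhat chain from $y$ to $y'$ gives $y'\in W_\xi yW_\eta$, whence $y'=y$.

In $Y$, the element $fb_\xi$ is thus a nonnegative combination of basis vectors of $t_{w_\xi}Y$, among them $b_\mu$. The operator $t_x$ sends each of these to a nonzero nonnegative combination of basis vectors. But $t_x(fb_\xi)=fb_\rho$ is either zero or the basis vector $b_{\lambda+\rho}$. Consequently

$$fb_\xi=b_\mu,\qquad t_xb_\mu=b_{\lambda+\rho}.$$

The first equality recovers $\mu$ from $\lambda$. So $t_x$ maps the basis of $t_{w_\xi}Y$ injectively to that of $Y^+$. It is onto because $Y^+=\mathbb Z[\Lambda]^Wb_\rho$. This finishes (a).

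Since this map is an isometry, $t_{x^{-1}}t_x=t_{w_\xi}$. The element $t_xt_{x^{-1}}$ has the same norm and contains $t_d$, so it equals $t_d$. Conjugation by $t_x$ and (9) now identify $t_{w_\xi}J_et_{w_\xi}$ with $K_0(\operatorname{Rep}Z_\sigma)$ as a based ring. Write $t_{y_\chi}$ for the element corresponding to $\chi$. Define the simple module $\mathcal V_\chi$ by

$$[\mathcal V_\chi]=t_xb_{y_\chi\xi}=(t_xt_{y_\chi}t_{x^{-1}})\,b_\rho .$$

These classes exhaust the basis vectors of $Y^+$ in the summands $\eta\in\Pi\xi$. The operator in parentheses is linear over the ring $Y^+$, so it is multiplication by $[\mathcal V_\chi]$. Hence $\chi\mapsto[\mathcal V_\chi]$ is a ring homomorphism.

For $\pi\in\Pi_\xi$, the invertible basis element $t_{w_\xi\pi}$ corresponds to a character $\zeta_\pi$. This gives the embedding in (b). We have $y_\chi\xi=y_{\chi'}\xi$ exactly when $y_{\chi'}\in y_\chi\Pi_\xi$. So the fibre over $\mathcal V_\chi$ consists of the pairwise distinct representations $\chi\otimes\zeta_\pi$. The multiplicity of $\mathcal V_{\chi_3}$ in $\mathcal V_{\chi_1}\boxtimes\mathcal V_{\chi_2}$ is therefore

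$$\sum_{\pi\in\Pi_\xi}\dim\operatorname{Hom}_{Z_\sigma}(\chi_1\otimes\chi_2,\chi_3\otimes\zeta_\pi)=\dim\operatorname{Hom}_{Z'}(\chi_1\otimes\chi_2,\chi_3),$$

since $\bigoplus\zeta_\pi$ is induced from the trivial representation of $Z'$. ∎

Let us compare this with [Ye25]. Condition 1 there singles out the cell of $w_\xi$, and full commutativity is no longer needed. In the cases Ye computes, his modules are indexed by the left-spherical elements of this cell that end with all the singular reflections. They therefore form our family $(\mathcal V_\chi)$. The repetitions in his tables, as for $\mathrm E_6$ at level $-3$, reflect a nontrivial $\Pi_\xi$. When $\Pi_\xi=1$, which always holds for $\mathrm G_2$, $\mathrm F_4$ and $\mathrm E_8$, the fusion rules of the family are exactly those of $Z_\sigma$.

We compute the spaces of intertwining operators independently of Ye's homomorphism, and do not prove that this particular map is injective. Nor do we compare our modules with his geometric construction outside the cases he treats.

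The table gives examples where the $\mathcal V_\chi$ are pairwise distinct and are all the simple $L_k$-modules in $\mathrm{KL}_k$. To check a row, list $\Xi$ by the affine Dynkin labels of level $\kappa$; the zero labels give $W_\eta$. In each row, $\Pi$ permutes the points with minimal $l(w_\eta)$ simply transitively, and $O$ is the only orbit of codimension $2a_0$.

*Table 1. Some complete fusion rings.*

| $\mathfrak g$ | $k$ | $W_\xi$ | $O$ | $Z_\sigma$ | simple modules |
|---|---|---|---|---|---|
| simply laced | $1-h^\vee$ | $W$ | zero | $G$ | infinitely many |
| $\mathrm G_2$ | $-3$ | $\mathrm A_2$ | minimal | $\mathrm{SL}_2$ | infinitely many |
| $\mathrm G_2$ | $-2$ | $\mathrm A_1$ | $\mathrm G_2(a_1)$ | $S_3$ | 3 |
| $\mathrm F_4$ | $-8$ | $\mathrm B_4$ | minimal | $\mathrm{Sp}_6$ | infinitely many |
| $\mathrm F_4$ | $-6$ | $\mathrm A_2\times\mathrm A_1$ | $\mathrm F_4(a_3)$ | $S_4$ | 5 |
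| $\mathrm E_8$ | $-28$ | $\mathrm D_8$ | $4\mathrm A_1$ | $\mathrm{Sp}_8$ | infinitely many |
| $\mathrm E_8$ | $-24$ | $\mathrm A_4\times\mathrm A_3$ | $\mathrm E_8(a_7)$ | $S_5$ | 7 |

We end with the related literature. Further results at individual non-admissible levels are listed in the last table of [Ye25].

*Table 2. Closest earlier results.*

| source | range | result |
|---|---|---|
| [Fi] | positive integer $k$, with a few exceptions | equivalence with semisimplified tilting modules |
| [LW] | admissible $k$ | the same, in types ADE; in the other types, assuming a negative-level equivalence whose proof is announced |
| [MY] | $\mathfrak{sl}_2$, admissible $k$ | projectives under fusion are tilting modules |
| [FG] | levels where the negative-level equivalence holds | a monoidal structure on $\mathrm{KL}_k$, transported by Ringel duality |
| [ALY] | $\mathfrak{sp}_{2n}$, $k=-1$ | semisimplicity |

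General rigidity criteria are due to Etingof and Penneys [EP] and to McRae [Mc]. The bibliography of [Mc] lists a paper in preparation on the Kazhdan–Lusztig category of $L_k$ at positive shifted level. We have not seen it, and it may overlap with our second theorem.

The link between cells and tensor ideals of tilting modules is due to Ostrik [Os]. Positive-level projectives are related to tilting modules in [So], and to their tensor ideals in [Co]. Shan, Yan and Zhao conjectured that the simple modules in the vacuum block are governed by the left cell of $w_\xi$ [SYZ]; part (a) above establishes this for ordinary modules. The equality $\mathbf a(w(\rho))=a_0$ also appears in [JSW], together with a multiplicity-one statement, checked type by type, that is close to the invertibility of $t_x$.
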